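# The Hall–Ho heat flow conjectures for random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hall and Ho conjectured that applying the heat flow to the characteristic polynomial of a random matrix has the same effect on the limiting zero distribution as changing the covariance of the matrix. We prove their additive and multiplicative conjectures for general initial matrices and all admissible parameters. In the additive case we also prove universality and a local law. In particular, the heat flow carries the characteristic polynomial of a GUE matrix to the circular law. The main step is that the logarithm of any linear combination of minors is determined, to leading order, by its second moment.

## 1. Introduction

### Models

Fix $s>0$ and let $D=\{\tau\in\mathbb C:|\tau-s|\le s\}$. For $\tau\in D$ choose $\alpha,\beta\in\mathbb C$ with $|\alpha|^2+|\beta|^2=s$ and $\alpha^2+\beta^2=s-\tau$. Let $(H_a)$ be the family of $N\times N$ matrices $\alpha E$ and $\beta E$, where $E$ runs through the Hermitian orthonormal basis
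$$E_{jj},\qquad (E_{jk}+E_{kj})/\sqrt2,\qquad i(E_{jk}-E_{kj})/\sqrt2\qquad(j<k).$$
With independent standard real Brownian motions $w_a$, put
$$Z(t)=N^{-1/2}\sum_a w_a(t)H_a,\qquad dB=B\Big(i\,dZ-\frac{s-\tau}{2}\,dt\Big),\quad B(0)=\mathbf 1 .$$
Write $Z_\tau=Z(1)$ and $B_\tau=B(1)$. Thus $Z_0$ is GUE, $Z_s$ is Ginibre, $B_0$ is unitary Brownian motion, and $B_s$ is standard Brownian motion on $GL_N(\mathbb C)$.

A *noise of type $\tau$* is a matrix
$$W=N^{-1/2}\sum_a\xi_aH_a ,$$
where the $\xi_a$ are independent real variables of mean 0 and variance 1, whose densities and third absolute moments are bounded by a constant $K$. For $\tau=s$ we also allow $(H_a)$ to be $(\sqrt sE_{jk})$ or $(\sqrt{s/2}\,E_{jk},\,i\sqrt{s/2}\,E_{jk})$. The definition covers $Z_\tau$, complex Wigner matrices, and real or complex matrices with independent entries, under these assumptions on the coordinates.

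Let $X_N$ be random matrices, independent of the noise, that converge almost surely in $*$-moments to an element $x$ of a tracial von Neumann algebra $(\mathcal A,\varphi)$. Let $z_\tau,b_\tau$ be the limits in $*$-moments of $Z_\tau,B_\tau$, taken free from $x$.

The Brown measure $\mu_y$ of $y\in\mathcal A$ is the compactly supported probability measure with potential
$$U_y(z):=\int\log|z-w|\,d\mu_y(w)=\lim_{\varepsilon\downarrow0}\tfrac12\varphi\log\big((z-y)(z-y)^*+\varepsilon\big);$$
see [MS, Ch. 11]. We write $\nu_q$ for the empirical zero measure of a polynomial $q$.

### Results

**Theorem 1 (additive conjecture, with universality).** Let $\tau_0,\tau\in D$, let $W$ be a noise of type $\tau_0$, and put
$$q_N(z)=\exp\Big(\frac{\tau-\tau_0}{2N}\partial_z^2\Big)\det(z-X_N-W).$$
Then $\nu_{q_N}\to\mu_{x+z_\tau}$ weakly, almost surely.

**Theorem 2 (multiplicative conjecture).** Let $\tau_0,\tau\in D$ and put
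$$q_N(z)=\exp\Big(-\frac{\tau-\tau_0}{2N}\big(z^2\partial_z^2-(N-2)z\partial_z-N\big)\Big)\det(z-X_NB_{\tau_0}).$$
Then $\nu_{q_N}\to\mu_{xb_\tau}$ weakly, almost surely.

Taking $\tau_0=\tau$ shows that these measures are also the limiting eigenvalue distributions of $X_N+Z_\tau$ and $X_NB_\tau$. So Theorem 1 with $W=Z_{\tau_0}$ proves Conjecture 2.3 of Hall and Ho [HH], and Theorem 2 proves its multiplicative counterpart in [HH, §2]. We do not address their conjectures about arbitrary polynomial sequences or the paths of individual zeros.

**Theorem 3 (local version).** In Theorem 1 let $W=Z_{\tau_0}$ and $N\ge2$, and let $X_N$ be any deterministic matrix. Let $\zeta_j$ be the zeros of $q_N$ and $\lambda_j$ the eigenvalues of $X_N+Z_\tau$. For $f\in C_c^2(\mathbb C)$,
$$\mathbb E\Big|\sum_j f(\zeta_j)-\sum_j f(\lambda_j)\Big|\le C_s\,\|\Delta f\|_{L^1}\log N .$$
If $X_N=0$, $s=\tau=1$ and $f$ is supported in the unit disk, the second sum may be replaced by $\frac N\pi\int f$.

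The norm $\|\Delta f\|_{L^1}$ is scale invariant. Hence the zeros of the heat-evolved GUE polynomial obey the circular law on all scales much larger than $\sqrt{\log N/N}$.

### Previous work

Hall and Ho [HH] proved an identity for second moments and verified their conjectures at the level of holomorphic moments. These moments do not determine a planar measure.

The best previous result is due to Assiotis [A], who proved the Gaussian additive conjecture in two families of cases:

* $X_N$ is a scalar plus an elliptic Gaussian matrix, and both the initial and the target ensembles are nondegenerate. The limit is then uniform on an ellipse.
* Up to rotation and translation, $X_N$ is bounded, deterministic and Hermitian, and the target noise is GUE. The limit then lies on a line.

These cases include Ginibre to semicircle. They include neither GUE to circular law nor general $X_N$, and [A] leaves universality open. I know of no earlier case of Theorem 2 with $\tau\ne\tau_0$ and a planar limit.

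When no flow is applied ($\tau=\tau_0$), convergence is due to Śniady [S] for nondegenerate additive Gaussian noise, and to Brailovskaya, Cook, Kemp and Parraud [BCKP] in the multiplicative case. We use neither result. Heat flow limits are also known for real-rooted polynomials under the backward flow [Kab], for independent coefficients [HHJK], and for independent roots [J].

### Method

Małecki and Pérez [MP] study matrix flows without following the eigenvalues, whose equations are singular at collisions. They apply Itô calculus to the elementary symmetric polynomials $e_k$, which are polynomials in the entries, and show that the martingale terms are negligible.

We too avoid following the zeros. Both heat flows act linearly on the $e_k$, however the zeros collide. To reach planar limits, we close the span of the $e_k$ under differentiation in the entries. This gives the space
$$\mathcal M=\operatorname{span}\{Y\mapsto\det Y_{IJ}:\ I,J\subset\{1,\dots,N\},\ |I|=|J|\},$$
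where the empty minor is 1. For a random matrix $A$, put $\Lambda(P,A)=\frac12\log\mathbb E|P(A)|^2$.

**Theorem 4 (self-averaging of minors).** There is $C=C(s,K)$ such that the following hold for all $N\ge2$, all $\tau\in D$ and all nonzero $P\in\mathcal M$.

(a) $\mathbb E\big|\log|P(Z_\tau)|-\Lambda(P,Z_\tau)\big|\le C\log N$.

(b) For every noise $W$ of type $\tau$,
$$\mathbb P\big(\big|\log|P(W)|-\Lambda(P,Z_\tau)\big|>CN^{1-1/400}\big)\le CN^{-9/8}.$$

(c) The bound in (b) holds with both $W$ and $Z_\tau$ replaced by $B_\tau$.

Comparing the logarithm with the second moment is the heuristic behind the conjectures in [HH]. Related comparisons for determinants are proved in [BBM] and [HS]. The difficulty here is that $q_N(z)$ is not given as a determinant, so there are no singular values to regularize. Section 2 provides a substitute.

**Notation.** Constants $C,c>0$ depend only on $s$ and $K$ unless indicated. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_{HS}$ for the operator, trace and Hilbert–Schmidt norms. We put $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and $|A|_2=N^{-1/2}\|A\|_{HS}$, so that $\|A\|_1\le N|A|_2$.

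## 2. The span of the minors

By multilinearity and the Cauchy–Binet formula, $\mathcal M$ is stable under the substitutions $Y\mapsto A+gYh$. Being finite dimensional, it is also stable under the holomorphic directional derivatives $\partial_H$. Write $\partial_{jk}=\partial_{E_{jk}}$. On $\mathcal M$,
$$\partial_{jk}\partial_{lm}=-\partial_{jm}\partial_{lk}.\tag{1}$$

For $P\in\mathcal M$ expand $P(A+Y)=\sum_{I,J}c_{IJ}(P;A)\det Y_{IJ}$, and define
$$R_\eta(P;A)^2=\sum_{I,J}\eta^{2|I|}|c_{IJ}(P;A)|^2=\sum_{m=0}^N\frac{\eta^{2m}}{m!^2}\|\nabla^mP(A)\|^2 .\tag{2}$$
Here $\|\nabla^mP\|^2=\sum|\partial_{j_1k_1}\cdots\partial_{j_mk_m}P|^2$, summed over all indices. The two expressions agree because each $c_{IJ}$ with $|I|=m$ occurs, up to sign, $m!^2$ times among these derivatives, and the other derivatives vanish.

For fixed $P\ne0$ write
$$L_\eta(A)=\log R_\eta(P;A),\qquad L_0(A)=\log|P(A)|.$$

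**Lemma 5.** Let $P\in\mathcal M$ be nonzero and let $\eta>0$.

(a) $L_\eta(A)$ is a convex function of $\log\eta$ with slope in $[0,N]$. It decreases to $L_0(A)$ as $\eta\downarrow0$.

(b) For real $t$ and $k\ge1$, $\big|\frac{d^k}{dt^k}L_\eta(A+tH)\big|\le C_k(\|H\|_1/\eta)^k$, with $C_1=1$.

(c) For $m\ge1$, $\|\nabla^{m-1}\partial_HP(A)\|^2\le\frac1m\|H\|_{HS}^2\|\nabla^mP(A)\|^2$.

(d) $|P(A+Y)|^2\le R_\eta(P;A)^2\det(\mathbf 1+\eta^{-2}Y^*Y)$.

(e) If $g$ is invertible and $Q(Y)=P(A+gY)$, then $R_\eta(P;A+gY)\le R_{\eta\|g^{-1}\|}(Q;Y)$.

(f) If $P(Y)=\det(T-gY)$ and $M=T-gA$, then $R_\eta(P;A)^2=\det(MM^*+\eta^2gg^*)$.

*Proof.* Part (a) is immediate from (2).

The norms $\|\nabla^mP\|$ are invariant under the change of variables $Y\mapsto UYV$ with $U,V$ unitary. In (b) and (c) we may therefore assume $H=\operatorname{diag}(h_j)$. Then
$$c_{IJ}(\partial_HP;A)=\sum_{j\notin I\cup J}\pm h_j\,c_{I\cup\{j\},J\cup\{j\}}(P;A).\tag{3}$$

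For (b), formula (3) gives $R_\eta(\partial_{jj}P;A)\le\eta^{-1}R_\eta(P;A)$. By the triangle inequality, $R_\eta(\partial_HP;A)\le\eta^{-1}\|H\|_1R_\eta(P;A)$. Iterating this and using Leibniz's rule, we find that $\psi(t)=R_\eta(P;A+tH)^2$ satisfies $|\psi^{(k)}|\le(2\|H\|_1/\eta)^k\psi$. Now differentiate $\frac12\log\psi$.

For (c), apply Cauchy–Schwarz to (3) and sum over $|I|=|J|=m-1$. Each pair $(I',J')$ of size $m$ arises $|I'\cap J'|\le m$ times. Hence
$$\sum_{|I|=m-1}|c_{IJ}(\partial_HP;A)|^2\le m\|H\|_{HS}^2\sum_{|I'|=m}|c_{I'J'}(P;A)|^2 .$$
Multiplying by $(m-1)!^2$ gives (c).

Part (d) follows from Cauchy–Schwarz and the identity $\sum_{I,J}|\det Y_{IJ}|^2=\det(\mathbf 1+Y^*Y)$. Part (e) is the chain rule applied to (2).

For (f), apply Cauchy–Binet to $M-gY=(M,\,-g)\binom{\mathbf 1}{Y}$. It shows that the numbers $\eta^{|I|}c_{IJ}$ are, up to sign, the maximal minors of the $N\times2N$ matrix $(M,\eta g)$. Their squared moduli sum to $\det(MM^*+\eta^2gg^*)$. ∎

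The factor $1/m$ in (c) is the gain over general polynomials. It is a form of the classical bound for fermion pair operators; compare [Y].

The next lemma removes the regularization. From now on $\eta_0=N^{-1/16}$.

**Lemma 6.** Let $A$ be a random matrix, $\Lambda\in\mathbb R$ and $t\ge1$. Suppose that
$$\mathbb E[L_\eta(A)-L_0(A)]\le CN^4\eta^{1/24}\qquad(0<\eta\le1).$$
Suppose also that, with probability at least $1-p$, we have $|L_\eta(A)-\Lambda|\le t$ for both $\eta=\eta_0$ and $\eta=2\eta_0$. Then $|L_0(A)-\Lambda|\le C't\log N$ with probability at least $1-p-CN^{-2}$.

*Proof.* Let $\eta_1=N^{-144}$. On the given event, convexity yields $0\le L_{\eta_0}-L_{\eta_1}\le2t\log_2(\eta_0/\eta_1)$. By Markov's inequality, $\mathbb P(L_{\eta_1}-L_0>1)\le CN^{-2}$. ∎

## 3. Additive noise

Each permitted family $(H_a)$ of type $\tau$ has at most $2N^2$ members, all of rank at most 2. A direct computation, using (1) for the second identity, gives
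$$\sum_a|\ell(H_a)|^2=s\sum_{j,k}|\ell(E_{jk})|^2\quad\text{for every complex-linear functional }\ell,\tag{4}$$
$$\sum_a\partial_{H_a}^2=-(s-\tau)\,\partial_{\mathbf 1}^2\quad\text{on }\mathcal M.\tag{5}$$
By (4), the $H_a$ span all matrices over $\mathbb C$. By duality, (4) also gives
$$\Big\|\sum_a t_aH_a\Big\|_{HS}^2\le s\sum_a|t_a|^2.\tag{6}$$
In particular $\|H_a\|_1\le\sqrt{2s}$.

### Very small scales

The following estimate is modelled on Kane's comparison of a polynomial with its derivatives [Kan].

**Lemma 7.** For every noise $W$, nonzero $P\in\mathcal M$ and $\eta>0$,
$$\mathbb E[L_\eta(W)-L_0(W)]\le CN^{13/4}\eta^{1/2}.$$

*Proof.* Let $d=\deg P\le N$. For $m\le d$, the vector $\nabla^mP(W)$ is a nonzero polynomial in $\xi$, so it is nonzero almost surely. Put $r_m=\|\nabla^{m+1}P(W)\|/\|\nabla^mP(W)\|$. By (2),
$$R_\eta(P;W)\le\sum_m\eta^m\|\nabla^mP(W)\|\le|P(W)|\prod_{m<d}(1+\eta r_m).$$
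Since $\log(1+u)\le\sqrt u$, we get $L_\eta-L_0\le\sum_{m<d}(\eta r_m)^{1/2}$.

Fix $m$ and let $v=\nabla^mP(W)$. By (4),
$$r_m^{1/2}\le(N/s)^{1/4}\sum_a\big(\|\partial_{\xi_a}v\|/\|v\|\big)^{1/2}.$$
Condition on all coordinates except $\xi_a$. Since $H_a$ has rank at most 2, $v$ is a vector polynomial of degree at most 2 in $\xi_a$. In a suitable orthonormal basis it has at most three nonzero components $v_l$. Therefore
$$\frac{\|v'\|}{\|v\|}\le\sum_l\Big|\frac{v_l'}{v_l}\Big|\le\sum_w\frac1{|\xi_a-w|},$$
where $w$ runs over at most six roots. Finally, $\mathbb E|\xi_a-w|^{-1/2}\le1+4K$ for all $w\in\mathbb C$. Summing over $a$ and $m$ proves the lemma. ∎

### Gaussian noise

Let $G=N^{-1/2}\sum_a\gamma_aH_a$ with independent standard Gaussians $\gamma_a$, for any permitted family of type $\tau$. For $f\in\mathcal M$ put $\tilde f(A)=\mathbb Ef(A+G)$. By (5),
$$\tilde f=\exp\Big(-\frac{s-\tau}{2N}\partial_{\mathbf 1}^2\Big)f\in\mathcal M.\tag{7}$$
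For a polynomial $F(\gamma)$, Parseval's identity for the Hermite expansion reads
$$\mathbb E|F|^2=\sum_m\frac1{m!}\sum_{a_1,\dots,a_m}|\mathbb E\,\partial_{a_1}\cdots\partial_{a_m}F|^2.$$
Take $F=f(G)$ and apply (4) in each index. This gives
$$\mathbb E|f(G)|^2=\sum_{m=0}^N\frac{(s/N)^m}{m!}\|\nabla^m\tilde f(0)\|^2.\tag{8}$$
In particular $\Lambda(P,G)=\Lambda(P,Z_\tau)$ for every family of type $\tau$.

The map $f\mapsto\tilde f$ commutes with derivatives. So (8) and Lemma 5(c) give the Bernstein inequality
$$\mathbb E|\partial_Hf(G)|^2\le\frac Ns\|H\|_{HS}^2\,\mathbb E|f(G)|^2.\tag{9}$$

Since $m\le N$ in (8), we also have $\sum_{j,k}\mathbb E|\partial_{jk}f(G)|^2\le(N^2/s)\,\mathbb E|f(G)|^2$. Iterating and inserting this in (2),
$$\mathbb ER_\eta(P;G)^2\le e^{2N\eta/\sqrt s}\,\mathbb E|P(G)|^2.\tag{10}$$

**Proposition 8.** Let $P\in\mathcal M$ be nonzero and $\Lambda=\Lambda(P,G)$. For all $\eta>0$,
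$$\mathbb E|L_0(G)-\Lambda|\le C\log N,\tag{11}$$
$$|\mathbb EL_\eta(G)-\Lambda|\le C(N\eta+\log N),\tag{12}$$
$$\mathbb E[L_\eta(G)-L_0(G)]\le CN\eta^{1/8}.\tag{13}$$

*Proof.* We reveal $G$ in steps, each of which halves the remaining variance. Let $G',G_1,G_2,\dots$ be independent copies of $G$, and define
$$h_k(A)=\tfrac12\log\mathbb E|P(A+2^{-k/2}G')|^2,\qquad S_k=\sum_{j=1}^k2^{-j/2}G_j.$$
Then $h_0(0)=\Lambda$, and
$$e^{2h_{k-1}(A)}=\mathbb E\,e^{2h_k(A+2^{-k/2}G_k)}.$$

Apply (9) to the translates of $f(Y)=P(A+2^{-k/2}Y)$. Together with Cauchy–Schwarz, it shows that $Y\mapsto h_k(A+2^{-k/2}Y)$ is $\sqrt{N/s}$-Lipschitz for $\|\cdot\|_{HS}$. By (6), $F=h_k(A+2^{-k/2}G_k)$ is therefore a 1-Lipschitz function of the Gaussian coordinates of $G_k$.

Gaussian concentration gives $\mathbb Ee^{2F}\le e^{2\mathbb EF+2}$, that is, $h_{k-1}(A)\le\mathbb EF+1$. By induction,
$$\Lambda\le\mathbb Eh_k(S_k)+k.$$

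Take $\eta=N^{-7}$, and take the least $k\ge1$ with $2^{-k}\le\eta^2/(4sN^2)$. Then $k\le C\log N$. By Lemma 5(d) and (6),
$$e^{2h_k(A)-2L_\eta(A)}\le\mathbb E\exp\big(2^{-k}\eta^{-2}\|G'\|_{HS}^2\big)\le\mathbb E\exp\Big(\frac{|\gamma|^2}{4N^2}\Big)\le2.$$
The matrix $S_k+2^{-k/2}G'$ has the law of $G$, and $\mathbb E\|G'\|_1\le N\sqrt s$. So Lemma 5(b) gives $\mathbb EL_\eta(S_k)\le\mathbb EL_\eta(G)+1$. Lemma 7 gives $\mathbb EL_\eta(G)\le\mathbb EL_0(G)+C$. Altogether,
$$\mathbb EL_0(G)\ge\Lambda-C\log N.$$
Also $\mathbb E(L_0-\Lambda)_+\le\mathbb Ee^{2(L_0-\Lambda)}=1$. This proves (11).

Now let $\eta>0$ be arbitrary. The lower bound in (12) follows from $L_\eta\ge L_0$. The upper bound follows from (10) and Jensen's inequality.

For $N^{-7}\le\eta\le1$, (13) follows from (11) and (12). For $\eta<N^{-7}$ it follows from Lemma 7. For $\eta>1$ use $L_\eta\le L_1+N\log\eta$. ∎

Estimate (11) is Theorem 4(a).

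### Proof of Theorem 4(b)

Let $G$ be the Gaussian matrix built from the same family as $W$, and let $\eta\in\{\eta_0,2\eta_0\}$. By Lemma 5(b), the $k$-th derivative of $L_\eta(W)$ in $\xi_a$ is bounded by $C(\sqrt N\eta)^{-k}$ for $k\le3$.

Replace the $\xi_a$ by Gaussians one at a time, using Taylor's formula and the equality of the first two moments. This gives
$$|\mathbb EL_\eta(W)-\mathbb EL_\eta(G)|\le CN^2(\sqrt N\eta)^{-3}\le CN^{11/16}.$$

Next reveal the $\xi_a$ one at a time. The martingale differences of $L_\eta(W)$ are bounded by $C(|\xi_a|+1)/(\sqrt N\eta)$. The inequalities of Burkholder and Minkowski give
$$\|L_\eta(W)-\mathbb EL_\eta(W)\|_{L^3}\le C\sqrt N/\eta\le CN^{9/16}.$$

By (12) and Markov's inequality, $|L_\eta(W)-\Lambda(P,Z_\tau)|\le CN^{15/16}$ outside an event of probability at most $CN^{-9/8}$. Lemmas 7 and 6 finish the proof. ∎

## 4. Brownian motion on $GL_N(\mathbb C)$

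We prove Theorem 4(c). By enlarging $C$ we may assume that $N$ is large. Write $B=B(1)$ and $\Lambda=\Lambda(P,B)$.

The Itô rules are $dZ\,dZ^*=dZ^*dZ=s\mathbf 1\,dt$ and $dZ\,dZ=(s-\tau)\mathbf 1\,dt$. They give
$$\mathbb EB(t)B(t)^*=e^{t\operatorname{Re}\tau}\mathbf 1,\qquad dB(t)^{-1}=\Big(-i\,dZ-\frac{s-\tau}2dt\Big)B(t)^{-1}.\tag{14}$$

**Step 1: norms.** We claim that
$$\mathbb P\Big(\sup_{t\le1}\|B(t)^{\pm1}\|>e^r\Big)\le e^{-cNr^2}\qquad(r\ge C).\tag{15}$$
Let $v$ be a unit row vector and $y=vB(t)$. Itô's formula gives
$$\log|y|^2=m_t-\tfrac12\langle m\rangle_t+t\operatorname{Re}\tau,\qquad dm=\frac{2\operatorname{Re}(i\,y\,dZ\,y^*)}{|y|^2}.$$
By (4), $\langle m\rangle_1\le4s/N$. Hence $\mathbb P(\sup_{t\le1}m_t>r)\le e^{-Nr^2/(8s)}$.

The unit sphere has a $\frac12$-net with at most $25^N$ points, and $\|B(t)\|\le2\max_v|vB(t)|$ over this net. A union bound proves (15) for $B(t)$. For the inverse, use (14) and column vectors. Integrating the tail,
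$$\mathbb E\sup_{t\le1}\|B(t)^{\pm1}\|\le C,\qquad\mathbb E(1+\|B\|)^{4N}\le e^{CN}.\tag{16}$$

**Step 2: the cost of regularizing.** We claim that
$$\mathbb E[L_\eta(B)-L_0(B)]\le CN\eta^{1/24}\qquad(0<\eta\le1).\tag{17}$$
As in [BCKP], we approximate the last increment by an affine Gaussian one. An $L^2$ approximation is enough here.

Put $\delta=\eta^{4/3}$ and $g=B(1-\delta)$, and write
$$B=g(\mathbf 1+i\sqrt\delta\,G+\mathcal E),\qquad G=\delta^{-1/2}\big(Z(1)-Z(1-\delta)\big).$$
The pair $(G,\mathcal E)$ is independent of $g$, and $G$ has the law of $Z_\tau$. The error $\mathcal E$ has the law of
$$i\int_0^\delta(B(t)-\mathbf 1)\,dZ-\frac{s-\tau}2\int_0^\delta B(t)\,dt.$$
Itô's isometry and (14) give $\mathbb E|B(t)-\mathbf 1|_2^2\le Ct$, and then $\mathbb E|\mathcal E|_2^2\le C\delta^2$.

Let $A=g+i\sqrt\delta\,gG$. By (16), $\mathbb E\|B-A\|_1\le CN\delta$. By Lemma 5(b), replacing $B$ by $A$ changes $\mathbb EL_\eta$ and $\mathbb EL_{2\eta}$ by at most $CN\eta^{1/3}$.

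Condition on $g$. The polynomial $Q(Y)=P(g+i\sqrt\delta\,gY)$ is a nonzero element of $\mathcal M$. With $\eta'=2\eta^{1/3}\|g^{-1}\|$, Lemma 5(e) gives
$$L_{2\eta}(A)-L_\eta(A)\le L_{2\eta}(A)-L_0(A)\le\log R_{\eta'}(Q;G)-\log|Q(G)|.$$
By (13) and (16), the right side has expectation at most $CN\eta^{1/24}$. Hence
$$\mathbb E[L_{2\eta}(B)-L_\eta(B)]\le CN\eta^{1/24}\qquad(0<\eta\le1).$$
Summing this over the scales $2^{-k}\eta$, $k\ge1$, proves (17) by monotone convergence.

**Step 3: the martingale term is small.** Let $\eta\in\{\eta_0,2\eta_0\}$. By Lemma 5(b), $L_\eta$ has bounded derivatives of every positive order and is $(N/\eta)$-Lipschitz for $|\cdot|_2$. By (14), the smooth function $u(t,g)=\mathbb EL_\eta(gB(1-t))$ is $(e^sN/\eta)$-Lipschitz in $g$ for the same norm.

The process $u(t,B(t))$ is a martingale running from $\mathbb EL_\eta(B)$ to $L_\eta(B)$. By Itô's formula and (6), its quadratic variation grows at rate at most $C\|B(t)\|^2/\eta^2$.

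Stop the martingale when $\|B(t)\|$ reaches $N^{1/8}$. The stopped quadratic variation is at most $CN^{3/8}$. The exponential martingale inequality and (15) give
$$\mathbb P\big(|L_\eta(B)-\mathbb EL_\eta(B)|>N^{13/16}\big)\le2e^{-cN^{5/4}}+e^{-cN\log^2N}.\tag{18}$$

**Step 4: comparison with the second moment.** Keep $\eta\in\{\eta_0,2\eta_0\}$. Jensen's inequality and (17) give
$$\Lambda\ge\mathbb EL_0(B)\ge\mathbb EL_\eta(B)-CN^{1-1/384}.$$

For the reverse bound put $l=\mathbb EL_\eta(B)+N^{13/16}$. By (15) and (18), there is a deterministic matrix $A_*$ with $\|A_*\|\le C$ and $L_\eta(A_*)\le l$. Lemma 5(d) shows that always
$$|P(B)|\le e^l(1+\|B-A_*\|/\eta)^N.$$
Outside the event in (18) we have the better bound $|P(B)|\le e^l$. By Cauchy–Schwarz, (16) and (18),
$$\mathbb E|P(B)|^2\le e^{2l}\big(1+e^{CN\log N-cN\log^2N}\big)\le2e^{2l}.$$

Thus $|\mathbb EL_\eta(B)-\Lambda|\le CN^{1-1/384}$ for both values of $\eta$. Now (17), (18) and Lemma 6 prove Theorem 4(c). ∎

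## 5. Proofs of Theorems 1–3

For a deterministic matrix $X$, define
$$\Lambda_N(z;X)=\tfrac12\log\mathbb E|\det M|^2,$$
where $M=z-X-Z_\tau$ in the additive case and $M=z-XB_\tau$ in the multiplicative case.

### Second moments

The next lemma is the deformation theorem of Hall and Ho [HH]. We include a short proof.

**Lemma 9.** Let $X_N=X$ be deterministic, and take $W=Z_{\tau_0}$ in the additive case. In both cases,
$$\tfrac12\log\mathbb E|q_N(z)|^2=\Lambda_N(z;X).$$

*Proof.* In the additive case, $\partial_{\mathbf 1}^2$ acts as $\partial_z^2$ on $f_z(Y)=\det(z-X-Y)$. So the transform (7) of $e^{(\tau-\tau_0)\partial_z^2/2N}f_z$ at parameter $\tau_0$ equals the transform of $f_z$ at parameter $\tau$. Now apply (8).

In the multiplicative case, let $T_k$ be the derivative of the representation $\wedge^k$. Evaluating on basis wedges shows that $\sum_{j,l}T_k(E_{jl})T_k(E_{lj})$ is the scalar $\kappa_k=k(N-k+1)$. Hence $\sum_aT_k(H_a)^2=(s-\tau)\kappa_k$.

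In Stratonovich form $dB=iB\circ dZ$, so
$$\begin{aligned}\mathbb E\big[\wedge^kB_\tau\otimes\overline{\wedge^mB_\tau}\big]&=\exp\Big(-\frac1{2N}\sum_a\big(T_k(H_a)\otimes1-1\otimes\overline{T_m(H_a)}\big)^2\Big)\\&=e^{-[(s-\tau)\kappa_k+(s-\bar\tau)\kappa_m]/2N}\exp\Big(\frac sN\sum_{j,l}T_k(E_{jl})\otimes\overline{T_m(E_{jl})}\Big).\end{aligned}$$
We have $e_k(XB_\tau)=\operatorname{Tr}(\wedge^kX\,\wedge^kB_\tau)$. Therefore, with $V_k=e^{-\tau\kappa_k/2N}e_k(XB_\tau)$, the moments $\mathbb E[V_k\overline{V_m}]$ do not depend on $\tau$.

The operator in Theorem 2 multiplies $z^{N-k}$ by $e^{(\tau-\tau_0)\kappa_k/2N}$. Expanding $\det(z-XB_{\tau_0})=\sum_k(-1)^ke_k(XB_{\tau_0})z^{N-k}$ gives the claim. ∎

### The limiting potential

We use the following known fact. If deterministic matrices $X_N$ converge in $*$-moments to $x$, then the joint $*$-moments of $(X_N,Z_\tau)$ and of $(X_N,B_\tau)$ converge in probability to those of the free pairs $(x,z_\tau)$ and $(x,b_\tau)$.

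Convergence of $Z_\tau$ is in [V], and convergence of $B_\tau$ for general parameters is in [BCC]. Both laws are invariant under unitary conjugation, so the joint statement follows from asymptotic freeness [V, Co].

**Lemma 10.** Let $X_N\to x$ in $*$-moments, with $X_N$ deterministic. Let $y=x+z_\tau$ in the additive case and $y=xb_\tau$ in the multiplicative case. For every $z\ne0$,
$$N^{-1}\Lambda_N(z;X_N)\to U_y(z).$$

*Proof.* Regard $\det M$ as a nonzero element of $\mathcal M$ evaluated at $Z_\tau$ or $B_\tau$. By Theorem 4, $(L_0-\Lambda_N)/N\to0$ in probability.

For $\varepsilon>0$ we have $L_0/N\le\frac12\operatorname{tr}\log(MM^*+\varepsilon)$. By convergence of moments, the right side tends in probability to $\frac12\varphi\log((z-y)(z-y)^*+\varepsilon)$. Letting $\varepsilon\downarrow0$ gives $\limsup\Lambda_N/N\le U_y(z)$.

For the lower bound, fix $\eta\in(0,1]$. By Lemma 5(f),
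$$L_\eta/N=\tfrac12\operatorname{tr}\log S,\qquad S=MM^*+\eta^2gg^*,$$
where $g=\mathbf 1$ in the additive case and $g=X_N$ in the multiplicative case. In the first case $S\ge\eta^2$. In the second, the identity $\bar zv=M^*v+B_\tau^*X_N^*v$ and Cauchy–Schwarz give
$$S\ge\frac{|z|^2}{1+\|B_\tau\|^2/\eta^2}.$$

In both cases, using (15) in the second, $S$ is bounded below by a positive constant with probability tending to 1. Its moments converge to those of a bounded operator $S_\infty\ge(z-y)(z-y)^*$. Therefore, in probability,
$$L_\eta/N\to\tfrac12\varphi\log S_\infty\ge U_y(z),$$
where the inequality is monotonicity of the logarithm.

By (13) or (17) and Markov's inequality, $(L_\eta-L_0)/N\le C\eta^{1/24}$ with probability at least $\frac12$. Since $\Lambda_N$ is deterministic, $\liminf\Lambda_N/N\ge U_y(z)-C\eta^{1/24}$. Let $\eta\downarrow0$. ∎

### Proof of Theorems 1 and 2

Fix $z\ne0$ and condition on $X_N$. The value $q_N(z)$ is a linear combination of the coefficients of the characteristic polynomial. So it equals $P(W)$ or $P(B_{\tau_0})$ for some $P\in\mathcal M$.

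This $P$ is nonzero. In the additive case its top-degree term is $(-1)^N\det Y$. In the multiplicative case $P(0)=z^N$.

The bounds in Theorem 4 are uniform in $P$ and summable in $N$. By Lemma 9 and Borel–Cantelli,
$$N^{-1}\big(\log|q_N(z)|-\Lambda_N(z;X_N)\big)\to0\quad\text{almost surely}.$$
Lemma 10 applies to almost every realization of $(X_N)$. By Fubini's theorem, almost surely
$$u_N:=N^{-1}\log|q_N|\to U_y\quad\text{Lebesgue-almost everywhere}.$$

Fix such an outcome. Both flows preserve monic polynomials of degree $N$, so $u_N(z)=\int\log|z-w|\,d\nu_{q_N}(w)$. Put $a_N=\int\log^+|w|\,d\nu_{q_N}(w)$. For each disk $\Omega$,
$$\sup_{w\in\mathbb C}\big\|\log|\cdot-w|-\log^+|w|\big\|_{L^2(\Omega)}<\infty.$$
Hence $u_N-a_N$ is bounded in $L^2(\Omega)$. Since $u_N$ has a finite limit almost everywhere, Fatou's lemma shows that $a_N$ is bounded. Thus $u_N$ is bounded in $L^2(\Omega)$, and so $u_N\to U_y$ in $L^1(\Omega)$.

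Taking Laplacians gives $\nu_{q_N}\to\mu_y$ vaguely. The limit is a probability measure, so the convergence is weak. ∎

### Proof of Theorem 3

For a nonzero polynomial $q$,
$$\sum_{q(\zeta)=0}f(\zeta)=\frac1{2\pi}\int\Delta f\,\log|q|.$$
By Theorem 4(a) and Lemma 9, both $\log|q_N(z)|$ and $\log|\det(z-X_N-Z_\tau)|$ lie within $C\log N$ of $\Lambda_N(z;X_N)$ in $L^1(\mathbb P)$, uniformly in $z$. Integrating against $|\Delta f|$ proves the first claim.

For $X_N=0$ and $s=\tau=1$, orthogonality of distinct minors of a Ginibre matrix gives
$$e^{2\Lambda_N(z;0)}=\frac{N!}{N^N}\sum_{j=0}^N\frac{(N|z|^2)^j}{j!}.$$
For $|z|\le1$ the sum lies between $\frac12e^{N|z|^2}$ and $e^{N|z|^2}$, because a Poisson variable of mean $N$ has median $N$. So on the unit disk $\Lambda_N(z;0)=N|z|^2/2+c_N+O(1)$, with $c_N$ independent of $z$. Since $\int\Delta f=0$ and $\frac1{2\pi}\int\Delta f\cdot\frac{N|z|^2}2=\frac N\pi\int f$, the second claim follows. ∎
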